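\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Oscillation of Hausdorff dimension]{Oscillation of Hausdorff dimension at the cusp of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Douady, Sentenac and Zinsmeister showed in 1997 that the Hausdorff dimension of the Julia set of $z^2+c$ is discontinuous from the right at $c=1/4$. We prove that it has no limit from the right: its graph accumulates on a vertical segment of positive length. In particular, the dimension has infinitely many local maxima and minima on $(1/4,\infty)$.
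\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a real parameter $c$, let $d(c)$ be the Hausdorff dimension of the Julia set of $z^2+c$. We are concerned with this function near $c=1/4$, the cusp of the Mandelbrot set, where the Julia set is the Jordan curve known as the \emph{cauliflower}.

Ruelle \cite{Ru2} proved that the dimension is real-analytic at hyperbolic parameters, and hence on $(1/4,\infty)$. Bodart and Zinsmeister \cite{BZ} showed that $d$ is continuous from the left at $1/4$, and McMullen \cite{Mc} obtained general continuity theorems for radial approach to parabolic maps. To the right of $1/4$ there is parabolic implosion. By work of Douady and Lavaurs \cite{Do,La}, the Julia sets accumulate on a family of \emph{Julia--Lavaurs sets}, indexed by a phase $\sigma\in\R/\Z$. Douady, Sentenac and Zinsmeister \cite{DSZ} used these sets to prove
\begin{equation}\label{dsz}
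1\le d(1/4)<\liminf_{c\downarrow 1/4}d(c)\le\limsup_{c\downarrow 1/4}d(c)<2 .
\end{equation}
Later, Urba\'nski and Zinsmeister \cite{UZ} showed that the dimension of the Julia--Lavaurs set is a real-analytic function of the phase. These results do not decide whether that function is constant on the real phases, or whether $d$ has a limit from the right. To the best of our knowledge the question has remained open. We settle it here.

\begin{theorem}[No Limit at the Cusp]\label{main}
We have
\[\liminf_{c\downarrow 1/4}d(c)<\limsup_{c\downarrow 1/4}d(c).\]
\end{theorem}

This follows from a more precise statement. The existence of the periodic function in it goes back in substance to \cite{DSZ}; the new assertion is that it is not constant.

\begin{theorem}[Wiggling of the Dimension]\label{profile}
There is a continuous, $1$-periodic, non-constant function $\Delta$ such that
\[d(1/4+\eps)=\Delta(\pi/\sqrt\eps)+o(1)\qquad\text{as }\eps\downarrow0 .\]
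\end{theorem}

The strategy is borrowed from the proof, by Inou and Mukherjee \cite{IM}, that certain parameter rays of the multicorns do not land (see also Hubbard and Schleicher \cite{HS}). The phase turns infinitely often on the way to a parabolic parameter, so convergence would make some function of the phase constant. In \cite{IM} that function is the Ecalle height along a dynamical ray, and Schwarz reflection turns its constancy into a symmetry which the Julia set does not have. We show that constancy of the dimension makes the Ecalle height along an arc of the cauliflower the boundary value of a holomorphic function, unless infinitely many moments of a conformal measure vanish. Schwarz reflection excludes the first alternative, and an expansion at the parabolic point excludes the second.

Two other ingredients are classical. The coding of Julia--Lavaurs sets by infinitely many conformal contractions comes from \cite{DSZ,UZ}. Transfer operators on holomorphic functions of two variables, one standing for $z$ and the other for $\bar z$, come from \cite{Ru1,Ru2}; compare \cite{JP}.

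Section \ref{background} recalls parabolic implosion. Section \ref{measures} describes the limits of the dimension through conformal measures. Section \ref{complex} continues the problem to complex phases and contains the reflection argument, and Section \ref{wiggle} completes the proofs. The argument uses no computer calculation. It gives no lower bound for the amplitude of $\Delta$.

\section{Parabolic Implosion of the Cauliflower}\label{background}

We work with $f_\eps(z)=z+z^2+\eps$, which is conjugate to $z^2+1/4+\eps$. Write $f=f_0$. Let $K$ be its filled-in Julia set, $J=\partial K$, and $U=\operatorname{int}K$. Then $U\cap\R=(-1,0)$. Put $\iota(z)=-1-\bar z$, and
\[
Q=\{z\in K:\ \Re z\le-1/2,\ \Im z\ge0\},\qquad W=\C\setminus[-1/4,\infty).
\]
Let $\lambda$ be the inverse branch of $f$ mapping $W$ onto the upper half-plane $\HH$, and let $\lambda_\eps:W\to\HH$ be the corresponding branch for $f_\eps$. Both send $\HH$ into $\{\Re z>-1/2\}$.

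We use the following standard facts on Fatou coordinates \cite{Do,Mi,Sh}. There is an attracting Fatou coordinate $\Phi:U\to\C$ with $\Phi\circ f=\Phi+1$ and $\Phi(-1/2)=0$. The repelling Fatou coordinate extends to a univalent map $\Theta:W\to\HH$ with $\Theta\circ\lambda=\Theta-1$. Its inverse extends to an entire function $\Psi$, which is real on $\R$ and univalent on a left half-plane. We normalize $\Theta$ so that, with one real constant $c_0$,
\begin{equation}\label{fatou}
\Phi(z)=-\frac1z+\log(-z)+c_0+O(z),\qquad \Theta(z)=-\frac1z+\log z+c_0+O(z)
\end{equation}
as $z\to0$ with $|\arg(-z)|\le3\pi/4$ and $0<\arg z\le3\pi/4$ respectively.

The set $D=\Psi^{-1}(U)\cap\HH$ is a $\Z$-periodic domain containing an upper half-plane. Its boundary is a simple periodic curve $\Gamma$. The strip $S=\Psi^{-1}(\C\setminus K)$ contains $\R$, and lies between $\Gamma$ and its mirror image. The B\"ottcher coordinate shows that $S/\Z$ has modulus $\pi/\log2$. We call $\Im w$ the \emph{Ecalle height} of $w$, and put
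\[y_*=\min_\Gamma\Im w,\qquad Z=\Theta(Q).\]
The arc $J\cap Q$ consists of the points with external angles in $[1/4,1/2]$. So $Z\cap\Gamma$ is a fundamental arc of $\Gamma$, with endpoints $\Theta(-1)-1$ and $\Theta(-1)$.

Extend $\Phi^{-1}$ from a right half-plane by $\beta(q)=\lambda(\beta(q+1))$. This gives a univalent map $\beta:\HH\to U\cap\lambda(\HH)$, which extends continuously to $\overline\HH$ with values in $U$. It is locally univalent at each real point other than $0,-1,-2,\dots$. For an integer $n\le0$, the function $\beta(n+p^2)$ of $p$ extends univalently from the first quadrant to a neighborhood of $0$. The map $\phi=\Theta\circ\beta:\HH\to D$ is an inverse branch of the lifted horn map. It satisfies
\[\phi(q+1)=\phi(q)+1,\qquad \phi(q)=q+i\pi+o(1)\quad(\Im q\to\infty),\]
and extends continuously to a map $\overline\HH\to D$.

\begin{lemma}[Ecalle Heights]\label{heights}
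We have $y_*>2$ and $Z\subset\{2<\Im w\le3.4\}$. For $q\in\HH$,
\[\Im q\le\Im(-1/\beta(q))\le\Im\phi(q)\le\Im q+3.4 .\]
If $\Im q\ge2$, then $|\Im\phi(q)-\Im q-\pi|$ and $\big|\log|\phi'(q)|\big|$ are at most $3e^{-2\pi\Im q}$.
\end{lemma}

\begin{proof}
Gr\"otzsch's inequality for the upper half of $S/\Z$ gives $y_*\ge\frac{\pi}{2\log2}-\frac{\log4}{2\pi}>2$. In the coordinate $e^{2\pi iq}$, the map $\phi$ is univalent on the unit disk and fixes $0$ with derivative $e^{-2\pi^2}$. Since $\pi+\frac{\log 4}{2\pi}<3.4$, Koebe's theorems give the upper bound for $\Im\phi$, the last assertion, and $\phi(\HH)\supset\{\Im w>3.4\}$. As $Q$ misses $\beta(\HH)$, the set $Z$ misses $\phi(\HH)$. Finally,
\begin{equation}\label{imag}
\Im\frac{-1}{f(z)}=\Big(1-\Big|\frac z{1+z}\Big|^2\Big)\Im\frac{-1}z .
\end{equation}
So $\Im(-1/\beta(q+n))$ decreases with $n$. By \eqref{fatou}, it tends to $\Im q$ as $n\to+\infty$ and to $\Im\phi(q)$ as $n\to-\infty$.
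\end{proof}

A sequence $\eps\downarrow0$ \emph{has phase} $\sigma\in\R$ if $N-\pi/\sqrt\eps\to\sigma$ for some integers $N=N(\eps)$.

\begin{theorem}[Douady--Lavaurs]\label{lavaurs}
Along such a sequence, $f_\eps^N\to\Psi(\Phi+\sigma)$ locally uniformly on $U$. Given a compact set $X\subset U$ and $\rho>0$, there is an $n_0$ such that $|f_\eps^j|<\rho$ on $X$ whenever $n_0\le j\le N-n_0$ and $\eps$ is small.
\end{theorem}

\begin{proof}
See \cite{La,Do,Sh}.
\end{proof}

\section{Conformal Measures in the Limit}\label{measures}

Throughout this section $\sigma$ is real and $1<t<2$. For $q\in\HH$, $m\ge0$ and $n\in\Z$, set
\[q_0=q,\qquad q_{m+1}=\phi(q_m)-\sigma,\qquad\beta_{m,n}(q)=\beta(q_m+n).\]
Let $\mathcal S_\sigma$ be the family of anticonformal injections $W\to\HH$ given by
\[\psi_k=\iota\circ\lambda^k\quad(k\ge1),\qquad\chi_{m,n}(z)=\iota\circ\beta_{m,n}(\Theta(z)-\sigma).\]
They map $Q$ into itself. Since they factor through the inclusion $\HH\subset W$, they contract the hyperbolic metric of $W$ uniformly on $Q$. The images of $\operatorname{int}Q$ are disjoint. Indeed, the sets $\lambda^k(\operatorname{int}Q)$, $k\ge0$, and $\beta(\HH)$ are distinguished by the time their points need to leave $\{\Re z>-1/2\}$. Hence the translates of $\Theta(\operatorname{int}Q)$ are disjoint from each other and from $\phi(\HH)$, and it remains to use that $\phi$ and $\beta$ are injective.

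For a word $\omega=(k_1,\dots,k_l)$, possibly empty, write $\psi_\omega=\psi_{k_1}\circ\dots\circ\psi_{k_l}$. For a conformal or anticonformal map $g$, we denote its scaling factor by $|g'|$, and put $\|g\|=\sup_Q|g'|$. For a measure $\nu$ we put $g_\flat\nu=g_*(|g'|^t\nu)$. The symbols $\lesssim$ and $\asymp$ denote comparison up to constant factors. Koebe's theorem gives $|g'|\asymp\|g\|$ near $Q$, for every $g$ injective on $W$.

\begin{definition}[Conformal Measure]
A probability measure $\nu$ on $Q$ is \emph{$t$-conformal of phase $\sigma$} if $\nu=\sum_{\psi\in\mathcal S_\sigma}\psi_\flat\nu$.
\end{definition}

If such a measure exists, then $\sum\|g\|^t\asymp1$ uniformly in $l$, the sum being over all $l$-fold compositions. By uniform contraction, $\sigma$ determines $t$.

\begin{lemma}[Area Estimate]\label{area}
Let $\eps\ge0$ be small, and let $B$ be a fixed disk in $Q$. Consider a family of univalent maps $\gamma:W\to\HH$ which commute with $\lambda_\eps$, are uniformly bounded on $Q$, and send $B$ to disjoint sets. Then for every disk $B'$ of radius $\rho$,
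\[\sum_{\gamma(B)\subset B'}\|\gamma\|^t\lesssim\rho^{2t-2},\]
uniformly in $\eps$ and locally uniformly in $t$.
\end{lemma}

\begin{proof}
Let $z\in B$ and $y=\gamma(z)$. Koebe's theorem, applied to the points $z$ and $\lambda_\eps(z)$, gives $|\gamma'(z)|\asymp|y-\lambda_\eps(y)|=|\lambda_\eps(y)^2+\eps|\asymp|y^2+\eps|$. Thus $\|\gamma\|^t\asymp\int_{\gamma(B)}|y^2+\eps|^{t-2}dA$. Now sum over $\gamma$, and apply the Cauchy--Schwarz inequality to the factors $|y\pm i\sqrt\eps|^{t-2}$.
\end{proof}

The lemma applies to the maps $\lambda_\eps^k$, and for $\eps=0$ to the maps $\iota\circ\psi$ with $\psi\in\mathcal S_\sigma$.

\begin{lemma}[Limit Measures]\label{limit}
Suppose that $d(1/4+\eps)\to t$ along a sequence of phase $\sigma$. Then there is a $t$-conformal measure of phase $\sigma$.
\end{lemma}

\begin{proof}
By \eqref{dsz}, $1<t<2$. Let $Q_\eps$ be the part of $J(f_\eps)$ in $\{\Re z<-1/2,\ \Im z>0\}$. Up to one point, it is the disjoint union of the sets $\iota\lambda_\eps^k(Q_\eps)$, $k\ge1$. The Hausdorff measure of a hyperbolic Julia set is finite and positive \cite{Su}. Its normalized restriction $\nu_\eps$ to $Q_\eps$ therefore satisfies
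\begin{equation}\label{epsconf}
\nu_\eps=\sum_{k\ge1}(\iota\lambda_\eps^k)_\flat\nu_\eps,\qquad\text{with exponent }d(1/4+\eps).
\end{equation}
Let $\nu$ be a weak limit. It lives on $Q$, by upper semicontinuity of filled-in Julia sets.

Put $\Lambda=\beta(\Theta-\sigma)$. For $z\in W$, Theorem \ref{lavaurs} shows that $f_\eps^N(\Lambda(z))\to z$. It also shows that the earlier iterates lie in $\HH$, since $f_\eps$ preserves the sign of $\Im z$ near $0$. Hence $\lambda_\eps^N\to\Lambda$, and $\iota\lambda_\eps^{(m+1)N-n}\to\chi_{m,n}$, locally uniformly on $W$. Of course $\iota\lambda_\eps^k\to\psi_k$ as well.

Fix $\rho>0$. The hyperbolic disk of $\HH$ centered at $i\sqrt\eps$ with highest point $i\rho$ is forward invariant under $\lambda_\eps$, and converges to $\{\Im(-1/z)>1/\rho\}$. By Lemma \ref{heights}, the latter set contains $\Lambda^{m_0}(Q)$ for some $m_0$. So for small $\eps$ we have $|\lambda_\eps^k|\le\rho$ on $Q$ for all $k\ge m_0N$. By Theorem \ref{lavaurs}, the same holds for those $k<m_0N$ whose distance from $N\Z$ exceeds a suitable constant. By Lemma \ref{area}, all these terms of \eqref{epsconf} have total mass $O(\rho^{2t-2})$ in the limit. The remaining terms are bounded in number and converge to distinct terms $\psi_\flat\nu$. Every $\psi\in\mathcal S_\sigma$ occurs among them once $\rho$ is small. Let $\rho\to0$.
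\end{proof}

For the rest of the section, $\nu$ is $t$-conformal of phase $\sigma$. Iterating its defining equation gives $\nu\ge\sum_{\omega,m,n}(\psi_\omega\chi_{m,n})_\flat\nu$. Therefore $\sum_\omega\|\psi_\omega\|^t<\infty$. The remainder in the iteration then tends to zero, so
\begin{equation}\label{induced}
\nu=\sum_{\omega,m,n}(\psi_\omega\chi_{m,n})_\flat\nu .
\end{equation}

\begin{lemma}[Mass of Disks]\label{frostman}
Every disk of radius $\rho$ has $\nu$-measure $O(\rho^{2t-2})$.
\end{lemma}

\begin{proof}
Expand $\nu$ over the compositions $g\circ\psi$, with $\psi\in\mathcal S_\sigma$, stopping as soon as $\|g\circ\psi\|\le\rho$. Fix $g$. The maps $\psi$ for which $g\psi(Q)$ meets the given disk have their images $\psi(Q)$ in a disk of radius $O(\rho/\|g\|)$. By Lemma \ref{area}, together they contribute $O(\|g\|^{2-t}\rho^{2t-2})$.

It remains to count the relevant $g$ with $\|g\|\asymp2^{-j}$. The sets $g(\operatorname{int}Q)$ lie in one disk of radius $O(2^{-j})$ and have area $\asymp4^{-j}$. They are nested or disjoint, so by uniform contraction they have bounded overlap. Their number is thus bounded. Since $t<2$, we can sum over $j$.
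\end{proof}

The next lemma will be needed in the form $t/4<2t-2$.

\begin{lemma}[A Lower Bound]\label{lower}
We have $t>8/7$.
\end{lemma}

\begin{proof}
We show that on $Z$ the maps $g=\Theta\psi_\omega\chi_{m,n}\Theta^{-1}$ satisfy $\sum|g'|^{8/7}>1.1$. Long compositions of these maps have derivative less than $1$. So if $t\le8/7$, the sum of $|g'|^t$ over $l$-fold compositions would exceed $1.1^l$ for large $l$, contradicting \eqref{induced}.

\emph{Step 1. $|\Theta'|\ge1/4$ on $Q$.} Let $z_0\in Q$, $z_k=\lambda^k(z_0)$, $p_k=1+2z_k$ and $v_k=z_k/(1+z_k)$. The numbers
\[e_k=|p_k|^{1/2}|z_k|^{-2}|p_1\cdots p_k|^{-1}\]
converge to $|\Theta'(z_0)|$. From $p_kp_{k-1}=(1+z_k)^4-z_k^4$ we get
\[(e_k/e_{k-1})^2=|1-v_k^4|^{-1}\ge(1+|v_k|^4)^{-1}\ge(1-|v_k|^2)^{0.42}.\]
The last inequality follows by taking logarithmic derivatives in $x=|v_k|^2$, since $2x(1-x)\le0.42(1+x^2)$. By \eqref{imag},
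\[\prod_{k\ge2}(1-|v_k|^2)=\frac{\Im(-1/z_1)}{\Im\Theta(z_0)} .\]
As $p_1^2=2p_0-1$ and $z_1\in K$, we have $\pi/4\le\arg p_1\le\pi/2$ and $1\le|p_1|\le1+\sqrt2$. Hence $4|z_1|^2\le1+|p_1|^2$, which gives $e_1>0.377$ and
\[\Im(-1/z_1)\ge\sqrt2\,|p_1|/(1+|p_1|^2)\ge1/2.\]
So $|\Theta'(z_0)|\ge0.377\cdot6.8^{-0.21}>1/4$.

\emph{Step 2. If $\zeta\in\HH$ and $|\zeta+1|\le1/8$, then $\sum_\omega|\psi_\omega'(\zeta)|^{8/7}\ge5.8$.} There are $2^{l-1}$ words whose letters add up to $l\geq1$. The corresponding points $\psi_\omega(\zeta)$ represent $f^{-l}\{\zeta,\bar\zeta\}$ modulo $\iota$ and complex conjugation. The mean of $-\log|\psi_\omega'(\zeta)|$ over these words is therefore the mean of $\log|(f^l)'|$ over $f^{-l}(\zeta)$. Since $|f'(z)|^2=4|f(z)+1/4|$, it equals
\[l\log2+\sum_{k=1}^l2^{-k}\log|\zeta-f^k(-1/2)| .\]
The distance in the first term is at most $7/8$ and the others are at most $9/8$, so the mean is at most $l\log2$. By convexity, the sum over all words is at least $1+\frac12\sum_{l\ge1}2^{-l/7}>5.8$.

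\emph{Step 3. If $q\in Z-\sigma$, then $\sum_{m\ge2}\sum_n|\beta_{m,n}'(q)|^{8/7}\ge0.95$.} For $m\ge2$, Lemma \ref{heights} gives $8<\Im q_m\le3.4+3.2m$ and $|dq_m/dq|>0.999$. Let $L=-1/\beta$. The harmonic function $\Im(L(q)-q)$ on $\HH$ takes values in $[0,3.4]$. Hence $|L'-1|\le3.4/(8\pi)<0.14$ at heights above $8$. So the points $L(q_m+n)$ have heights at most $Y=6.8+3.2m$, and their real parts increase with $n$ in steps between $0.86$ and $1.14$. Jensen's inequality for the Cauchy distribution gives $\int_\R(1+x^2)^{-8/7}dx\ge\pi4^{-1/7}>2.57$. Comparing the sum with an integral, and using $Y\ge13.2$, we get
\[\sum_n|\beta_{m,n}'(q)|^{8/7}\ge0.84\Big(\frac{2.57}{1.14}-\frac1Y\Big)Y^{-9/7}\ge1.82\,Y^{-9/7}.\]
Also $\sum_{m\ge2}Y^{-9/7}\ge\frac{3.5}{3.2}\,13.2^{-2/7}>0.523$, which proves the claim.

In Step 3 we have $|\beta_{m,n}(q)|\le1/8$, so Step 2 applies to $\zeta=\iota\beta_{m,n}(q)$. Finally, $4^{-8/7}\cdot5.8\cdot0.95>1.1$.
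\end{proof}

We now pass to the repelling Fatou coordinate. A \emph{branch} is one of the maps
\[g=\Theta\circ\psi_\omega\circ\iota\circ\beta_{m,n}:\HH\to Z\cap D .\]
Let $T_x$ denote translation by $x$, and define
\[
\mu_0=\Theta_\flat\nu,\quad\mu_{m+1}=(\phi T_{-\sigma})_\flat\mu_m,\quad
\mu=\sum_{m\ge0,\,n\in\Z}(T_n)_*\mu_m,\quad\mathfrak m=\iota_*\nu .
\]
By Lemma \ref{heights}, unit squares have bounded $\mu$-measure. By \eqref{induced},
\begin{equation}\label{branches}
\mu_0=\sum_g(gT_{-\sigma})_\flat\mu_0,\qquad
\mathfrak m=\sum_{\gamma\in\mathcal G}(\gamma T_{-\sigma})_\flat\mu_0 .
\end{equation}
Here $\mathcal G$ consists of the maps $\beta_{m,n}=\Psi(\phi(q_m)+n)$, and of the maps $\Psi(g-k)$ with $g$ a branch and $k\ge1$.

\begin{definition}[Cusps]
A \emph{cusp} of $\Gamma$ is a point $\Theta\psi_\omega\psi_{k+1}(-1)$ with $k\ge1$.
\end{definition}

The map $\psi_k$ acts on external angles by $\theta\mapsto1/2-\theta/2^k$. So the cusps correspond to the dyadic angles in $(1/4,1/2)$, and are dense in $Z\cap\Gamma$. At each cusp, and at the endpoints of $Z\cap\Gamma$, the domain $D$ contains a sector of angle greater than $\pi$.

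\begin{lemma}[Branches near a Cusp]\label{cusp}
For each cusp $\sigma_0$ there is a conformal map $h$, univalent on $\iota(W)$, with $h(0)=\sigma_0$ and the following properties. Near $0$, it sends $U$ into $D$ and $\C\setminus K$ into $S$. The maps $h\circ\gamma$ and $h\circ\bar\gamma$, for $\gamma\in\mathcal G$, are distinct branches. The images of all other branches avoid a neighborhood of $\sigma_0$.
\end{lemma}

Here $\bar\gamma$ means $\gamma$ followed by complex conjugation.

\begin{proof}
We have $\psi_1(z)=\lambda(\bar z)$, so $\psi_k\psi_1(z)=\psi_{k+1}(\bar z)$. Thus $\Theta\psi_\omega\psi_{k+1}\iota$ and $\Theta\psi_\omega\psi_k\psi_1\iota$ differ by precomposition with complex conjugation. Let $h$ be the holomorphic one. The maps $h\circ\gamma$ and $h\circ\bar\gamma$ are then exactly the branches whose word begins with $(\omega,k+1)$ or $(\omega,k,1)$.

Any other word either is a proper prefix $\omega'$ of one of these two, or departs from both at some letter. In the first case the images accumulate on $\Gamma$ only at $\Theta\psi_{\omega'}(-1)\ne\sigma_0$. In the second case, the action on angles shows that they accumulate on $\Gamma$ only within finitely many closed arcs which miss $\sigma_0$.
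\end{proof}

\section{Complex Phases and Schwarz Reflection}\label{complex}

The aim of this section is the following statement.

\begin{lemma}[Constancy Forces Vanishing Moments]\label{moments}
Let $1<t<2$, and suppose that every real phase has a $t$-conformal measure. Then for some real phase,
\begin{equation}\label{vanish}
\int_{D/\Z}e^{2\pi ikw}\,d\mu(w)=0\qquad\text{for all }k\ge1 .
\end{equation}
\end{lemma}

Here is an outline. We build trace class operators $A_\sigma$, holomorphic in $\sigma$, whose determinant $\det(1-A_\sigma)$ vanishes for real $\sigma$ and hence identically. The family stays continuous as $\sigma$ reaches $\Gamma$. At a cusp its second derivative blows up like an operator of rank one, and the vanishing of the determinant gives an equation between the cusp and its Ecalle height. Reflection shows that this equation must be trivial, which for real phases means \eqref{vanish}.

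Assume the hypothesis of the lemma, and put $s=t/4$. By Lemma \ref{lower}, we can fix $\kappa$ with
\begin{equation}\label{kappa}
\max(s,\ t-1,\ 2t-2-s)<\kappa<2t-2 .
\end{equation}

Let $\sigma_*\in Z\cap\Gamma$ have height $y_*$. It is not an endpoint of this arc, because of the sectors mentioned above. Let $I$ be the vertical segment from $\bar\sigma_*$ to $\sigma_*$. We can choose $\delta\in(0,1/4)$ with $\dist(Z,I+k)>2\delta$ for all integers $k\ne0$. For a large half-integer $R$, put
\begin{gather*}
Z_\delta=\{w\in D:\dist(w,Z)<\delta\},\\
X_1=\{q\in\overline\HH:\ |q|\le R,\ |q-k|\ge\delta\text{ for all }k\in\Z\setminus\{0\}\},\qquad X_2=\sqrt{X_1},
\end{gather*}
with the root in the first quadrant. Then $w-\sigma\in X_1$ for all $w\in\overline{Z_\delta}$ and $\sigma\in I$.

A branch with $m=0$ and $n\ge1$ has \emph{type 1}, and is regarded as a function of $q\in X_1$. Every other branch has \emph{type 2}, and is regarded as a function of $p=\sqrt q\in X_2$. In these variables the branches have no singular or critical points. We write $g_\sigma$ to show the dependence on the phase, and put
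\[a_g=\|\psi_\omega\|(1+m+|n|)^{-2},\qquad\text{so that }\sum_g a_g^t<\infty .\]
The minimum height on $\phi(\overline\HH)\subset D$ is $y_*+4\eta$ for some $\eta>0$. Let $\mathcal O$ be the rectangle $|\Re(\sigma-\sigma_*)|<1$, $|\Im\sigma|<y_*+\eta$.

\begin{lemma}[Extension of Branches]\label{extension}
There are Jordan domains $V_i\supset X_i$ such that all branches of type $i$ extend to one neighborhood of $\overline{V_i}\times\overline{\mathcal O}$. Each extension is jointly holomorphic or jointly antiholomorphic, takes values in $Z_\delta$, and satisfies $|g_\sigma'|\asymp a_g$.
\end{lemma}

\begin{proof}
On a thin neighborhood of $X_2$, the function $\phi(p^2)$ is locally univalent with values in $D\cap\{\Im w>y_*+3\eta\}$. For $|\Im\sigma|<y_*+2\eta$ it follows that $\Im q_m>\eta$ for all $m\ge1$. In the coordinate $e^{2\pi iq}$, the map $\phi-\sigma$ is a univalent strict contraction of the disk fixing $0$. Hence $q_m=m(i\pi-\sigma)+O(1)$, with $\Im(i\pi-\sigma)\ge\eta$, and $|dq_m/dp|\asymp1$. By \eqref{fatou} and Koebe's theorem,
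\[|\beta_{m,n}|\asymp(1+m+|n|)^{-1},\qquad|\beta_{m,n}'|\asymp(1+m+|n|)^{-2}.\]
The same estimates hold for $m=0$. For large positive $n$ use $\Phi^{-1}(q+n)$, and for large negative $n$ use $\Psi(\phi(p^2)+n)$. The remaining $n$ are finite in number.

These maps are equicontinuous. So on sufficiently thin neighborhoods of the $X_i$, all $\iota\beta_{m,n}$ take values in $U$ and as close to $Q$ as we wish. The maps $\psi_\omega$ preserve $U\cap W$ and $Q$, and do not expand the hyperbolic metric of $W$. The lemma follows.
\end{proof}

Let $w_g$ be the value of $g$ at $q=i$, $\sigma=\Re\sigma_*$. By the Schwarz lemma, the values of $g$ on $V_i\times\mathcal O$ lie within bounded hyperbolic distance of $w_g$ in $D$. With Koebe's and Cauchy's estimates this gives, for $x\notin D$ and $j=1,2$,
\begin{equation}\label{whitney}
|g_\sigma-x|\asymp|w_g-x|,\qquad|\partial^jg_\sigma|\lesssim|w_g-x|,\qquad|\partial^j\log g_\sigma'|\lesssim1 .
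\end{equation}
Here $\partial=\partial/\partial\sigma$, and an antiholomorphic branch is conjugated before it is differentiated. Define
\[E_\alpha(x)=\sum_ga_g^t|w_g-x|^{-\alpha}.\]
By \eqref{branches}, $E_\alpha(x)\asymp\int|w-x|^{-\alpha}d\mu_0$ for $x\notin D$, with $\mu_0$ of phase $\Re\sigma_*$. So Lemma \ref{frostman} gives
\begin{equation}\label{potential}
\sup_{x\notin D}E_\kappa(x)<\infty .
\end{equation}

On $D\times\overline S$, take the continuous branch of $\log(w-\sigma)$ which is principal for real $\sigma$. The resulting root $\sqrt{w-\sigma}$ extends continuously to $\overline D\times\overline S$. Choose Jordan domains with $X_i\subset V_i''\Subset V_i'\Subset V_i$. There is a neighborhood $\mathcal N\subset\mathcal O$ of $I$, symmetric in $\R$, such that
\[w-\sigma\in V_1'',\qquad\sqrt{w-\sigma}\in V_2''\qquad(w\in\overline{Z_\delta},\ \sigma\in\mathcal N\cap\overline S).\]
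As $\Gamma$ is a simple curve, we can choose a closed Jordan domain $\Sigma\subset\mathcal N\cap\overline S\cap\{\Im\sigma>-1\}$ which contains a neighborhood of $\Re\sigma_*$ and a relative neighborhood of $\sigma_*$ in $\overline S$.

We consider functions $F(z,z')$ which are holomorphic in $z$ and antiholomorphic in $z'$. For a holomorphic family $g$ of locally univalent maps of a simply connected domain, put
\begin{align*}
(g^\sharp F)(z,z')&=\big(g_\sigma'(z)\overline{g_{\bar\sigma}'(z')}\big)^{t/2}F\big(g_\sigma(z),g_{\bar\sigma}(z')\big),\\
(\bar g^\sharp F)(z,z')&=\big(g_\sigma'(z)\overline{g_{\bar\sigma}'(z')}\big)^{t/2}F\big(\overline{g_{\bar\sigma}(z')},\overline{g_\sigma(z)}\big).
\end{align*}
The first factor is the \emph{weight}. It is chosen positive for real $\sigma$ and $z=z'$. Both expressions are holomorphic in $(z,\sigma)$ and antiholomorphic in $z'$.

Let $\mathcal H$ be the Hilbert space of pairs $F=(F_1,F_2)$ of square integrable functions of this kind on $V_1\times V_1$ and $V_2\times V_2$. For $\sigma\in\Sigma$ and $w,w'\in Z_\delta$, define
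\begin{multline*}
(P_\sigma F)(w,w')=F_1(w-\sigma,w'-\bar\sigma)\\
+2^{-t}(w-\sigma)^{-s}\,\overline{(w'-\bar\sigma)^{-s}}\,F_2\big(\sqrt{w-\sigma},\sqrt{w'-\bar\sigma}\big).
\end{multline*}
This is the sum of the pullbacks of $F_1$ by $w\mapsto w-\sigma$ and of $F_2$ by $w\mapsto\sqrt{w-\sigma}$. Note that $|w'-\bar\sigma|>1$. Our operator is
\[(A_\sigma F)_i=\sum_{g\text{ of type }i}g^\sharp P_\sigma F .\]

Restriction from $V_i\times V_i$ to a relatively compact product subdomain is a trace class operator between Bergman spaces (compare \cite{Ru1}). Each operator below factors through such a restriction. Its trace norm $\|\cdot\|_1$ is therefore controlled by the supremum of its output, taken over all $F$ with $|F_i|\le1$ on $V_i'\times V_i'$.

We recall some facts on determinants \cite{Si}. The function $\det(1-A)$ and the adjugate $\Adj(A)=\det(1-A)(1-A)^{-1}$ extend to entire functions of the trace class operator $A$, bounded on bounded sets. The derivative of the determinant in the direction $B$ is $-\tr(\Adj(A)B)$. If $\ker(1-A)$ has dimension one, then $\Adj(A)$ has rank one. It is then the product of a vector fixed by $A$ and a functional fixed by $A$, each unique up to a scalar.

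\begin{lemma}[The Transfer Operator]\label{operator}
The family $A_\sigma$ is continuous in trace norm on $\Sigma$ and holomorphic in the interior, and $\det(1-A_\sigma)\equiv0$. For real $\sigma\in\Sigma$,
\[\Adj(A_\sigma)F=\hat\nu_\sigma(F)\,u_\sigma,\qquad\text{where }\ \hat\nu_\sigma(F)=\int(P_\sigma F)(w,w)\,d\mu_0(w),\]
and $u_\sigma$ has no zeros on the diagonals of $V_i'\times V_i'$.
\end{lemma}

\begin{proof}
The term of $g$ is continuous on $\Sigma$, holomorphic in the interior, and of size $O(a_g^t|w_g-\sigma|^{-s})$. By H\"older's inequality and \eqref{potential}, any tail of the series is $O\big((\sum_{\rm tail}a_g^t)^{1-s/\kappa}\big)$. So the series converges uniformly.

Let $\sigma$ be real. By \eqref{branches}, $\hat\nu_\sigma\circ A_\sigma=\hat\nu_\sigma$. So the determinant vanishes on a real interval, and hence on $\Sigma$.

On the diagonals, $\hat\nu_\sigma$ is a positive measure and $A_\sigma$ is a positive operator. It is built from uniform hyperbolic contractions between each pair of the domains $V_i'$, and the logarithms of the weights are uniformly Lipschitz. By bounded distortion, for each Lipschitz function $v\ge0$ the iterates $A_\sigma^lv$ lie between two fixed positive multiples of $\hat\nu_\sigma(v)$, up to an error tending to $0$. Let $u$ be a real Lipschitz fixed function, with positive and negative parts $u^\pm$. Then $|u|\le A_\sigma^l|u|$, with equality $\hat\nu_\sigma$-almost everywhere. So $\min(A_\sigma^lu^+,A_\sigma^lu^-)$ vanishes almost everywhere, and one of the numbers $\hat\nu_\sigma(u^\pm)$ is zero. It follows that $u$ is positive, negative, or identically zero. Thus such functions form a space of dimension at most one. Since elements of $\mathcal H$ are determined by their diagonal values, $\ker(1-A_\sigma)$ is spanned by a function positive on the diagonals.
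\end{proof}

To describe the singularity at a cusp, let $\mathcal F$ consist of the following maps and their complex conjugates:
\begin{itemize}
\item the maps $g+n$, for a branch $g$ and $n\in\Z$, with the type of $g$;
\item the maps $\phi(q_m)+n$, for $m\ge0$ and $n\in\Z$, with type 2.
\end{itemize}
For $\gamma\in\mathcal F$, put $a_\gamma=a_g$ in the first case and $a_\gamma=1$ in the second, and define the base point $w_\gamma$ as before. We have $|\Im w_\gamma|>2$, and the sum of $a_\gamma^t$ over base points in a unit square is bounded. Fix $\xi\in\R$, and define
\[(G_\sigma)_i=\sum_{\gamma\in\mathcal F\text{ of type }i}\gamma^\sharp k_\xi,\qquad k_\xi(\zeta,\zeta')=(\xi-\zeta)^{-s-2},\]
with the principal power. The terms are $O(a_\gamma^t|w_\gamma-\xi|^{-s-2})$, so $G_\sigma\in\mathcal H$ is holomorphic on $\mathcal O$. For $\sigma\in\Sigma$ and $y$ in a small complex disk about $y_*$, put
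\[H(\sigma,y)=\big(\Adj(A_\sigma)G_\sigma\big)_2\big(0,\sqrt{2i\bar y}\,\big).\]
This function is continuous, holomorphic in $y$, and holomorphic in $\sigma\in\operatorname{int}\Sigma$.

\begin{lemma}[Blow-up at a Cusp]\label{blowup}
Every cusp $\sigma_0$ sufficiently close to $\sigma_*$ satisfies $H(\sigma_0,\Im\sigma_0)=0$.
\end{lemma}

\begin{proof}
Take $h$ from Lemma \ref{cusp}. For large integers $j$, put
\[x_j=\Psi(\xi-j)\sim1/j,\qquad r_j=\Psi'(\xi-j)\sim1/j^2,\qquad\sigma_j=h(x_j)\in\operatorname{int}\Sigma .\]
Let $\ell(F)=F_2(0,\sqrt{\sigma_0-\bar\sigma_0})$. We claim that there is a constant $C\ne0$ with
\begin{equation}\label{claim}
r_j^{s+2-t}\|\partial A_{\sigma_j}\|_1^2\to0,\qquad
r_j^{s+2-t}\,\partial^2A_{\sigma_j}\to C\,\ell(\cdot)\,G_{\sigma_0}\quad\text{in trace norm.}
\end{equation}
This implies the lemma. Indeed, differentiating $\det(1-A_\sigma)=0$ twice gives
\[\tr\big(\Adj(A_\sigma)\,\partial^2A_\sigma\big)=O(\|\partial A_\sigma\|_1^2),\]
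so $\ell(\Adj(A_{\sigma_0})G_{\sigma_0})=0$.

To prove the claim, let $|F_i|\le1$ on $V_i'\times V_i'$. In the term $g^\sharp P_\sigma F$, let $(w,w')$ be the point where $P_\sigma F$ is evaluated. By \eqref{whitney}, the first two $\sigma$-derivatives of $w-\sigma$ are $-1+O(|w-\sigma|)$ and $O(|w-\sigma|)$. Hence the first derivative of the term is $O(a_g^t|w_g-\sigma|^{-s-1})$. The second derivative is the weight of $g$ times
\begin{equation}\label{second}
\frac{2^{-t}s(s+1)}{(w-\sigma)^{s+2}}\Big(\overline{(w'-\bar\sigma)^{-s}}\,F_2\big(0,\sqrt{w'-\bar\sigma}\big)+O(|w-\sigma|^{1/2})\Big).
\end{equation}

For large $j$, each map $h\circ\Psi(\gamma-j)$ with $\gamma\in\mathcal F$ and $|w_\gamma-\xi|<j/2$ is a branch of the same type as $\gamma$, by Lemma \ref{cusp}. Call these branches \emph{near}, and the others \emph{far}. The same lemma and Koebe's theorem for $\Psi$ show that far branches satisfy $|w_g-\sigma_j|\gtrsim1/j$. For near branches, Koebe's theorem gives
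\[a_g\asymp r_ja_\gamma,\qquad|w_g-\sigma_j|\asymp r_j|w_\gamma-\xi| .\]

By \eqref{potential}, the far branches contribute $O(1+j^{s+1-\kappa})$ to $\partial A_{\sigma_j}$. The near ones contribute at most a constant times
\[r_j^{t-s-1}\sum_{|w_\gamma-\xi|<j/2}a_\gamma^t|w_\gamma-\xi|^{-s-1}\lesssim r_j^{t-s-1}j^{1-s}\asymp j^{s+3-2t}.\]
Since $1<t<2$ and $\kappa>t-1$, both contributions are $o(j^{s+2-t})$. This is the first part of \eqref{claim}.

The far branches contribute $O(j^{s+2-\kappa})$ to $\partial^2A_{\sigma_j}$, and this is $o(r_j^{t-s-2})$ by \eqref{kappa}. After multiplication by $r_j^{s+2-t}$, the near terms are dominated by a constant times the summable family $a_\gamma^t|w_\gamma-\xi|^{-s-2}$. So it suffices to find the limit for each fixed $\gamma$.

Let $(\zeta,\zeta')$ be the point at which $\gamma^\sharp$ evaluates a function, and let $z=\Psi(\zeta-j)$, so that $w=h(z)$. The weight of the branch is $(1+o(1))|h'(0)|^tr_j^t$ times that of $\gamma$. Moreover, $w'\to\sigma_0$, and
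\[w-\sigma_j=-h'(0)(x_j-z)(1+o(1)),\qquad x_j-z=r_j(\xi-\zeta)(1+o(1)).\]
We must check the determination of the power. The principal logarithm of $x-z$ is continuous for $z\in U$ and $x>0$. As $U$ is a Jordan domain, it is locally connected at $0$. Hence $\log(h(z)-h(x))-\log(x-z)$ tends to a single value of $\log(-h'(0))$ as $z,x\to0$. Thus
\[(w-\sigma_j)^{-s-2}=C_1r_j^{-s-2}(\xi-\zeta)^{-s-2}(1+o(1)),\]
with $C_1\ne0$ independent of $\gamma$. Inserting this in \eqref{second} gives the limit $C\ell(F)\gamma^\sharp k_\xi$, uniformly in $F$. This proves \eqref{claim}.
\end{proof}

The next step is the counterpart of the reflection argument of \cite{IM}.

\begin{lemma}[Reflection]\label{reflection}
The function $H$ vanishes identically.
\end{lemma}

\begin{proof}
Cusps are dense, so $H(\sigma,\Im\sigma)=0$ on an open arc $\Gamma_0\subset\Gamma$ about $\sigma_*$. Let $\mathcal R$ be a conformal map from the lower half-plane onto $\operatorname{int}\Sigma$ whose continuous extension sends a real interval onto $\Gamma_0$.

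Suppose that some $\partial_y^kH(\sigma,\Im\sigma)$ is not identically zero on $\Gamma_0$. Take the least such $k\ge1$, and a point $\sigma_1\in\Gamma_0$ where it is non-zero. By Rouch\'e's theorem, for $\sigma\in\Sigma$ near $\sigma_1$ the function $\partial_y^{k-1}H(\sigma,\cdot)$ has exactly one zero $y(\sigma)$ near $\Im\sigma_1$. This zero is continuous in $\sigma$ and holomorphic in the interior. On $\Gamma_0$ it equals the Ecalle height $\Im\sigma$.

The holomorphic functions $y\circ\mathcal R$ and $\mathcal R-i\,y\circ\mathcal R$ therefore have real boundary values on an interval. By Schwarz reflection both extend across it, and so does $\mathcal R$. Thus some open sub-arc of $\Gamma_0$ is a regular analytic arc. This is impossible, since the sub-arc contains a cusp, where $D$ contains a sector of angle greater than $\pi$.

Hence $H(\sigma,\cdot)\equiv0$ for every $\sigma\in\Gamma_0$. Reflecting $H(\mathcal R(\cdot),y)$ for each fixed $y$ now gives $H\equiv0$.
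\end{proof}

\begin{proof}[Proof of Lemma \ref{moments}]
Take $\sigma=\Re\sigma_*$. By Lemmas \ref{operator} and \ref{reflection}, the function $\hat\nu_\sigma(G_\sigma)\,(u_\sigma)_2(0,\cdot)$ vanishes on an open set, and hence on $V_2$. Since $(u_\sigma)_2(0,0)\ne0$, we get $\hat\nu_\sigma(G_\sigma)=0$. By \eqref{branches} and the definition of $\mu$, this says that
\[\int_D\big((\xi-w)^{-s-2}+(\xi-\bar w)^{-s-2}\big)\,d\mu(w)=0 .\]
This holds for every real $\xi$. Multiply by $e^{2\pi ik\xi}$, with $k\ge1$, and integrate over $[0,1]$. By periodicity, we may instead integrate $\xi$ over $\R$ and $w$ over $D/\Z$. The second summand then gives $0$, and the first gives a non-zero constant times $e^{2\pi ikw}$. This is \eqref{vanish}.
\end{proof}

\section{Wiggling of the Dimension}\label{wiggle}

It remains to exclude \eqref{vanish}. Fix a real phase $\sigma$ and a $t$-conformal measure, with $1<t<2$. We need the shape of $\mathfrak m$ near the parabolic point. The leading term suffices unless $t=3/2$. In that case we use the second term, which records the absence of mass at small Ecalle heights.

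\begin{lemma}[Expansion at the Parabolic Point]\label{expansion}
There are constants $a,b>0$ with the following property. Let $F$ be a $C^2$ function on $\overline\HH$, supported in $\{\rho/2\le|z|\le2\rho\}$, whose derivatives of order $j\le2$ are $O(\rho^{-j})$. Then for small $\rho$,
\[\int F\,d\mathfrak m=a\int_\HH F\,|z|^{2t-4}\big(1+(2-t)\Re z\big)\,dA-b\int_\R F\,|x|^{2t-2}dx+O(\rho^{2t}).\]
\end{lemma}

\begin{proof}
We first work in the Fatou coordinate. Let $G$ be a $C^2$ function on $\overline\HH$, supported in a disk of radius $O(1/\rho)$, whose derivatives of order $j\le2$ are $O(\rho^j)$. We claim that
\begin{equation}\label{euler}
\int G\,d\mu=a\int_\HH G\,dA-b\int_\R G\,dx+O(1).
\end{equation}
Put $v(y)=\int_\R G(x+iy)\,dx$, so that $v^{(j)}=O(\rho^{j-1})$. The midpoint rule gives $\sum_nG(w+n)=v(\Im w)+O(\rho)$. Only $O(1/\rho)$ of the measures $\mu_m$ contribute, so
\[\int G\,d\mu=\int\sum_{m\ge0}e_m\,v(y_m)\,d\mu_0+O(1).\]
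Here $y_m(w)$ is the height of $(\phi T_{-\sigma})^m(w)$, and $e_m(w)$ is the $t$-th power of the modulus of the derivative of this map.

By Lemma \ref{heights}, $e_m\to e_\infty$ and $y_m-m\pi\to y_\infty$ exponentially fast, uniformly on $Z$. Since $3e^{-4\pi}<10^{-4}$, the same lemma gives
\[y_\infty>1.99,\qquad e_\infty>0.99,\qquad\sum_m|e_m-e_\infty|<0.01 .\]
A second application of the midpoint rule gives
\[\sum_{m\ge0}v(y_\infty+m\pi)=\frac1\pi\int_0^\infty v\,dy-\Big(\frac{y_\infty}\pi-\frac12\Big)v(0)+O(1).\]
So \eqref{euler} holds with
\[a=\frac1\pi\int e_\infty\,d\mu_0,\qquad
b=\int\Big(e_\infty\Big(\frac{y_\infty}\pi-\frac12\Big)-\sum_m(e_m-e_\infty)\Big)d\mu_0 .\]
The last integrand exceeds $0.1$, so $b>0$.

By \eqref{branches}, near $0$ we have $\mathfrak m=\Psi_\flat\mu$ in the sector $0\le\arg z\le2\pi/3$, where $\Psi$ stands for the inverse of $\Theta$. Likewise $\mathfrak m=(\beta T_{-\sigma})_\flat\mu$ in the sector $\pi/3\le\arg z\le\pi$. By an angular partition of unity, we may assume that $F$ is supported in one of these. The relevant coordinate $w=\Theta(z)$ or $w=\Phi(z)+\sigma$ is real on the real side of the sector, and $w'(z)=z^{-2}(1+z+O(z^2))$. Apply \eqref{euler} to $G=\rho^{-2t}F|w'|^{-t}$. Back in the coordinate $z$, the two densities are $|w'|^{2-t}$ and $|w'|^{1-t}$, and expanding them gives the lemma.
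\end{proof}

\begin{lemma}[Some Moment Does Not Vanish]\label{nonzero}
The equalities \eqref{vanish} cannot all hold.
\end{lemma}

\begin{proof}
Suppose that they do. The function
\[w\mapsto\int_{D/\Z}\frac{d\mu(\zeta)}{e^{2\pi i(w-\zeta)}-1}\]
is holomorphic on $S$. Expanding in a geometric series shows that it vanishes on $\R$, and hence on $S$.

Take a cusp and its chart $h$. Let $\widetilde{\mathfrak m}$ be the sum of $\mathfrak m$ and its mirror image in $\R$. By Lemma \ref{cusp} and \eqref{branches}, $\mu=h_\flat\widetilde{\mathfrak m}$ near the cusp. In the variables $w=h(x)$, $\zeta=h(z)$, the kernel is $1/(2\pi ih'(x)(x-z))$ plus a function holomorphic near $(0,0)$. Let $c(z)$ be the product of $|h'(z)|^t$ with a smooth cutoff of small support, equal to $1$ near $0$. It follows that for small $x>0$,
\[\mathcal C(x)=\int\frac{c(z)\,d\widetilde{\mathfrak m}(z)}{x-z}\]
agrees with a function holomorphic near $0$.

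Take $\theta\in C_c^\infty(1,2)$ with $\int\theta(x)x^j\,dx=0$ for $0\le j\le4$, and put
\[M(\alpha)=\int\theta(x)x^\alpha dx,\qquad k(z)=\int\frac{\theta(x)\,dx}{x-z}.\]
The function $k$ is smooth on each closed half-plane, with boundary values $k_\pm$ satisfying $k_+-k_-=2\pi i\theta$. It is $O(|z|^{-6})$ at infinity. Since $\mathcal C$ is holomorphic,
\begin{equation}\label{small}
\int c(z)\,\rho^{-1}k(z/\rho)\,d\widetilde{\mathfrak m}(z)=\int\mathcal C(\rho x)\theta(x)\,dx=O(\rho^5).
\end{equation}

Now apply Lemma \ref{expansion} in each half-plane, using a dyadic partition of unity. The error at radius $r$ is $O(\rho^{-1}\min(1,(\rho/r)^6)\,r^{2t})$, and these errors add up to $O(\rho^{2t-1})$. Write
\[c(z)\big(1+(2-t)\Re z\big)=c(0)+c_1z+c_2\bar z+O(|z|^2),\qquad c(0)>0 .\]
Then the left side of \eqref{small} equals
\begin{equation}\label{twoterms}
a\,c(0)J_0\,\rho^{2t-3}+\big(ac_1J_1+ac_2J_2-b\,c(0)J_3\big)\rho^{2t-2}+O(\rho^{2t-1}).
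\end{equation}
Here $J_0,J_1,J_2$ are the integrals over $\C$ of $k(z)|z|^{2t-4}$ times $1,z,\bar z$, and
\[J_3=\int_\R(k_++k_-)|x|^{2t-2}dx .\]
Stokes' formula $\int k\,\bar\partial F\,dA=\pi\int\theta F\,dx$, applied to $F=\bar z|z|^{2t-4}$ times $1,z,\bar z$, gives
\[J_0=\frac{\pi M(2t-3)}{t-1},\qquad J_1=\frac{\pi M(2t-2)}{t-1},\qquad J_2=\frac{\pi M(2t-2)}t .\]

\emph{Case 1. $t\ne3/2$.} Then $2t-3$ is not an integer, so we can choose $\theta$ with $M(2t-3)\ne0$. The first term of \eqref{twoterms} contradicts \eqref{small}.

\emph{Case 2. $t=3/2$.} Now $J_0=J_1=J_2=0$. Cauchy's theorem for $zk(z)$ in each half-plane gives $J_3=-4\int_{-\infty}^0xk(x)\,dx$. Applying it to $zk(z)\log z$ in each half-plane and subtracting gives
\[\int_{-\infty}^0xk(x)\,dx=-\int\theta(x)\,x\log x\,dx .\]
We can choose $\theta$ so that this is non-zero. Since $b>0$, the second term of \eqref{twoterms} contradicts \eqref{small}.
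\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{profile}]
Fix $\sigma\in\R$. By \eqref{dsz} and Lemma \ref{limit}, every limit of $d(1/4+\eps)$ along a sequence of phase $\sigma$ lies in $(1,2)$ and is the exponent of a conformal measure of that phase. This exponent is unique; call it $\Delta(-\sigma)$. Thus $d(1/4+\eps)\to\Delta(x)$ whenever $\eps\downarrow0$ and $\pi/\sqrt\eps\to x$ in $\R/\Z$. A diagonal argument shows that $\Delta$ is continuous. Compactness of $\R/\Z$ then gives $d(1/4+\eps)-\Delta(\pi/\sqrt\eps)\to0$.

If $\Delta$ were constant, Lemma \ref{moments} would give \eqref{vanish}, contrary to Lemma \ref{nonzero}. So the limit values of $d(c)$ as $c\downarrow1/4$ fill the interval $[\min\Delta,\max\Delta]$, which has positive length.
\end{proof}

Since $\pi/\sqrt\eps$ runs through the circle $\R/\Z$ infinitely often, we also obtain the following.

\begin{corollary}[Infinitely Many Extrema]
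The real-analytic function $d$ on $(1/4,\infty)$ has infinitely many local maxima and infinitely many local minima in every interval $(1/4,1/4+\eps)$.
\end{corollary}

\begin{thebibliography}{DSZ97}

\bibitem[BZ96]{BZ}
O.~Bodart and M.~Zinsmeister.
\newblock Quelques r\'esultats sur la dimension de Hausdorff des ensembles de Julia des polyn\^omes quadratiques.
\newblock {\em Fund. Math.}, 151:121--137, 1996.

\bibitem[Dou94]{Do}
A.~Douady.
\newblock Does a Julia set depend continuously on the polynomial?
\newblock {\em Proc. Sympos. Appl. Math.}, 49:91--138, 1994.

\bibitem[DSZ97]{DSZ}
A.~Douady, P.~Sentenac, and M.~Zinsmeister.
\newblock Implosion parabolique et dimension de Hausdorff.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 325:765--772, 1997.

\bibitem[HS14]{HS}
J.~H. Hubbard and D.~Schleicher.
\newblock Multicorns are not path connected.
\newblock In {\em Frontiers in Complex Dynamics}, pages 73--102. Princeton University Press, 2014.

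\bibitem[IM16]{IM}
H.~Inou and S.~Mukherjee.
\newblock Non-landing parameter rays of the multicorns.
\newblock {\em Invent. Math.}, 204:869--893, 2016.

\bibitem[JP02]{JP}
O.~Jenkinson and M.~Pollicott.
\newblock Calculating Hausdorff dimension of Julia sets and Kleinian limit sets.
\newblock {\em Amer. J. Math.}, 124:495--545, 2002.

\bibitem[Lav89]{La}
P.~Lavaurs.
\newblock {\em Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}.
\newblock PhD thesis, Universit\'e de Paris-Sud, Orsay, 1989.

\bibitem[McM00]{Mc}
C.~T. McMullen.
\newblock Hausdorff dimension and conformal dynamics II: Geometrically finite rational maps.
\newblock {\em Comment. Math. Helv.}, 75:535--593, 2000.

\bibitem[Mil06]{Mi}
J.~Milnor.
\newblock {\em Dynamics in One Complex Variable}.
\newblock Princeton University Press, 3rd edition, 2006.

\bibitem[Rue76]{Ru1}
D.~Ruelle.
\newblock Zeta-functions for expanding maps and Anosov flows.
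\newblock {\em Invent. Math.}, 34:231--242, 1976.

\bibitem[Rue82]{Ru2}
D.~Ruelle.
\newblock Repellers for real analytic maps.
\newblock {\em Ergodic Theory Dynam. Systems}, 2:99--107, 1982.

\bibitem[Shi00]{Sh}
M.~Shishikura.
\newblock Bifurcation of parabolic fixed points.
\newblock In {\em The Mandelbrot Set, Theme and Variations}, pages 325--364. Cambridge University Press, 2000.

\bibitem[Sim05]{Si}
B.~Simon.
\newblock {\em Trace Ideals and Their Applications}.
\newblock American Mathematical Society, 2nd edition, 2005.

\bibitem[Sul83]{Su}
D.~Sullivan.
\newblock Conformal dynamical systems.
\newblock In {\em Geometric Dynamics}, Lecture Notes in Math. 1007, pages 725--752. Springer, 1983.

\bibitem[UZ01]{UZ}
M.~Urba\'nski and M.~Zinsmeister.
\newblock Geometry of hyperbolic Julia--Lavaurs sets.
\newblock {\em Indag. Math.}, 12:273--292, 2001.

\end{thebibliography}

\end{document}
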